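\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cO}{{\cal O}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gr}{\mathfrak{r}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tG}{\widetilde G}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sec}[1]{\bigskip\medskip\centerline{\scshape #1}\bigskip}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
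\newtheorem{Def}{Definition}

\begin{document}

\title{Fourier coefficients of metaplectic forms\\ below the convexity bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We break the convexity bound $|m|^{1/4+\eps}$ for the Fourier coefficients of automorphic forms on the $n$-fold cover of $\SL_2$, for every $n\ge 3$ and every number field containing the $n$-th roots of unity. The results are unconditional. They apply to cusp forms, theta functions and unitary Eisenstein series.

For every index $m$ we save a factor $\exp(\theta\log|m|/\log\log|m|)$, with $\theta>0$ absolute. For Hecke eigenforms and squarefree $m$ we save a power of $|m|$, unless $m$ has a prime factor of norm $|m|^{1-o(1)}$. If $m$ is squarefree with only small prime factors, we reach the Weyl exponent $1/6$. A fixed power saving at prime indices is not obtained.
\end{abstract}

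\Sec{1. Introduction}

\noindent
1.1 Normalize the Fourier coefficients $a(m)$ of a modular form to have size one on average. Weil's estimate for Kloosterman sums \cite{W} then gives $a(m)\ll |m|^{1/4+\eps}$. In half-integral weight, going beyond this bound for squarefree $m$ was a long-standing problem. It was solved by H.~Iwaniec \cite{I} and W.~Duke \cite{D}, using the explicit evaluation of Sali\'e sums. Another approach goes through Waldspurger's formula and subconvexity for $L$-functions.

Forms of half-integral weight live on the double cover of $\SL_2$. T.~Kubota \cite{Ku} introduced automorphic forms on the $n$-fold cover, and showed that the coefficients of the Eisenstein series are Dirichlet series formed with Gauss sums of order $n$. Bounds for these series and for their residues, the coefficients of theta functions, are basic in the study of Gauss sums at primes (\cite{HP}, \cite{P2}, \cite{DDHL}).

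For $n\ge 3$ neither of the two approaches applies. The coefficients of the cubic theta function are known explicitly \cite{P1}, and some coefficients of higher theta functions follow from Hecke relations \cite{KP}. For Kubota's series and their residues at a general index, the bound in the literature is the convexity bound $|m|^{1/4+\eps}$ (\cite{P2}; \cite{DDHL}, Sect.~1.2; \cite{FDH}, Sect.~6). For cubic cusp forms, A.~Dunn (\cite{Du}, Sect.~1.2) notes that he knows no bound stronger than the one implied by the Rankin--Selberg method. Poincar\'e series and Weil's estimate do give $|m|^{1/4+\eps}$ for cusp forms as well, so this is the bound to beat in all cases.

\medskip\noindent
1.2 Let $n\ge 3$, and write $|m|$ for the norm of $m$. We prove that for all $m$
$$
a(m)\ll |m|^{1/4}\exp\Bigl(-\theta\,\frac{\log|m|}{\log\log|m|}\Bigr),\qquad \theta<\frac{\log 2}{16}.
$$
The saving exceeds every power of $\log|m|$. We also prove that for every squarefree ideal $\gd$ dividing $m$
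$$
a(m)\ll |m|^{\eps}\bigl(\N\gd^{1/2}+(|m|/\N\gd)^{1/4}\bigr).
$$
An amplified version of the second bound saves a power for all squarefree $m$ having no prime factor of norm greater than $|m|^{1-\eta}$. This is the analog of Iwaniec's theorem for such indices. For prime $m$ we fall short of that analog, as we prove only the first bound there.

\medskip\noindent
1.3 Several ingredients are borrowed. Raising the level and using positivity is Iwaniec's device \cite{I}. Amplification by Hecke operators is due to Duke, Friedlander and Iwaniec \cite{DFI}. Twists by characters were used to bound individual coefficients by Duke and Iwaniec \cite{DI}. Fouvry and Michel \cite{FM} obtained logarithmic savings from the mean absolute value of Kloosterman sums. Our second bound has the shape of Heath-Brown's bound \cite{HB} for Dirichlet $L$-functions of composite conductor. Finally, we use the well-known fact that genuine spherical functions vanish on certain double cosets (cf. \cite{Mc}). What is new is the choice of two kinds of level at which absolute values of Kloosterman sums already give a large saving.

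\Sec{2. Kloosterman sums and motivations}

\noindent
2.1 This section is informal, and no later argument depends on it. View a fixed form as a form of level $\gq$. Bessel's inequality for the $m$-th Poincar\'e series gives roughly
\begin{equation}
\label{rough}
|a(m)|^2\ll \N\gq\,\Bigl(1+\sum_{c\in\gq,\ |c|\ll|m|}\frac{|\Kl(m,m;c)|}{|c|}\Bigr).
\end{equation}
Here the Kloosterman sum is twisted by the $n$-th power residue symbol modulo $c$. Weil's estimate turns the right side into $\N\gq+|m|^{1/2+\eps}$. So, any level of norm up to $|m|^{1/2}$ is free of charge.

Let $\gp$ be a prime dividing both $\gq$ and $m$. If $\gp$ divides $c$ exactly once, the factor of the Kloosterman sum at $\gp$ is a complete sum of a nontrivial character, so it vanishes. We pay for the condition $\gp\mid c$ and receive the condition $\gp^2\mid c$. The net gain is $\N\gp^{1/2}$.

\medskip\noindent
2.2 If $m$ has no convenient divisor, take $\gq=\gr^2$, where $\gr$ is a product of $s$ small primes not dividing $m$. Keep only the Fourier coefficients whose indices lie in the square class of $m$ modulo each of these primes. The result is a form of level $\gr^2$ with the same $m$-th coefficient. For $n\ge 3$ its squared norm has dropped by a factor at least $2^s$.

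At each prime of $\gr$ the normalized Kloosterman sum is typically twice a cosine. Its maximum $2$ would cancel the gain, but its quadratic mean is only $\sqrt2$. So, we gain $2^{s/2}$ in (\ref{rough}). One can take $s$ close to $\frac14\log|m|/\log\log|m|$.

\Sec{3. Main results}

\noindent
3.1 {\scshape Notation\ } Fix $n\ge 3$ and a number field $F$ containing the group $\mu_n$ of $n$-th roots of unity. Fix an embedding $\mu_n\subset{\mathbb C}^*$. Let $\A$ be the ring of adeles and $\psi$ a nontrivial character of $F\backslash\A$. Absolute values are normalized so that the product formula holds.

Let $S$ be a finite set of places containing the archimedean ones and the divisors of $2n$, such that $\psi_v$ has conductor $\cO_v$ for $v\notin S$. For $v\notin S$ write $\gp_v$, $\varpi_v$, $q_v$ for the prime ideal, a uniformizer and the order of the residue field. Set $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$. Ideals are those of the ring $\cO_S$ of $S$-integers, and $\N$ is their norm. Thus $|c|=\N(c\cO_S)$ for $c\in F^*$.

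Let $G=\SL_2$, and let $U$ be the upper unipotent subgroup. Choose Haar measures giving volume one to $F\backslash\A$, and to $\cO_v$ and $G(\cO_v)$ for $v\notin S$.

\medskip\noindent
3.1.1 Denote by $\tG_v$, $\tG_S$, $\tG_{\A}$ the metaplectic extensions of $G(F_v)$, $G(F_S)$, $G(\A)$ by $\mu_n$. We recall their properties (\cite{Ku}, \cite{Ma}, \cite{Mo}). The upper and lower unipotent subgroups lift uniquely. Write $u(x)$ and $\bar u(x)$ for the lifts, and set
$$
w(t)=u(t)\bar u(-t^{-1})u(t),\qquad h(t)=w(t)w(-1),\qquad \sigma(c)=w(-c^{-1}).
$$
So, $h(t)$ lies over $\left(\begin{smallmatrix}t&0\\0&1/t\end{smallmatrix}\right)$ and $\sigma(c)$ over $\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. In $\tG_v$ one has
\begin{equation}
\label{steinberg}
h(t)u(x)h(t)^{-1}=u(t^2x),\quad h(t)h(t')=(t,t')_v\,h(tt'),\quad w(1)h(t)=h(t^{-1})w(1),
\end{equation}
where $(\ ,\ )_v$ is the Hilbert symbol of order $n$.

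For $v\notin S$ the subgroup $K_v$ generated by $u(\cO_v)$ and $\bar u(\cO_v)$ maps isomorphically onto $G(\cO_v)$. Let $K_v(e)\subset K_v$ consist of the elements whose lower left entry lies in $\gp_v^e$. For $e\ge1$ it is generated by $u(\cO_v)$, $h(\cO_v^*)$ and $\bar u(\gp_v^e)$. Similarly, $u(F)$ and $\bar u(F)$ generate a copy of $G(F)$ in $\tG_{\A}$. The subgroups $\tG_v\subset\tG_{\A}$ for distinct $v$ commute.

A function $f$ is {\it genuine} if $f(\zeta g)=\zeta f(g)$ for $\zeta\in\mu_n$. For genuine functions on $G(F)\backslash\tG_{\A}$ set
$$
\langle f,f'\rangle=\int_{G(F)\backslash G(\A)}f\ov{f'},\qquad
W_m(f,g)=\int_{F\backslash\A}f(u(x)g)\psi(-mx)\,dx .
$$

\medskip\noindent
3.2 For an adelic row vector $r$ set $\|r\|=\prod_v\max(|r_1|_v,|r_2|_v)$. The height of $g\in G(\A)$ is $\hgt(g)=\sup\|rg\|^{-1}$, taken over $0\ne r\in F^2$. Let $\cT$ be the space of continuous genuine functions $f$ on $G(F)\backslash\tG_{\A}$, right $K_v$-invariant for all $v\notin S$, such that for some $B$
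$$
\int_{\hgt(g)\le Y}|f(g)|^2dg\ll(\log Y)^B\qquad(Y\ge2).
$$
For a continuous genuine function $\alpha$ of compact support on $\tG_S$ set
$$
(f*\alpha)(g)=\int_{G(F_S)}f(gg')\ov{\alpha(g')}\,dg' .
$$

\begin{Def}
A function $\varphi$ is {\it admissible} if it is a finite sum of functions $f*\alpha$ with $f\in\cT$.
\end{Def}

The following genuine functions are admissible, provided they are $K_v$-invariant for $v\notin S$.
\begin{itemize}
\item Smooth vectors in $L^2$, such as cusp forms and theta functions. Indeed, a smooth vector is a finite sum of convolutions of smooth vectors with test functions \cite{DM}.
\item Eisenstein series on the unitary axis, attached to $K$-finite sections. They are $O(\hgt)$ by \cite{MW}, so they lie in $\cT$. Besides, an automorphic form satisfies $\varphi=\varphi*\alpha$ for some $\alpha$ (\cite{HC}, Theorem~1).
\end{itemize}

Fix a compact set $\Omega\subset F_S^*$. From now on $m\in\cO_S$ and $y\in F_S^*$ are subject to
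$$
|m|\ge3,\qquad my^2\in\Omega .
$$
The squares have finite index in $F_S^*$, so every $m$ admits such a $y$ if $\Omega$ is large enough. The {\it normalized Fourier coefficient} of $\varphi$ is
$$
a(m,y)=|m|^{1/2}\,W_m(\varphi,h(y)).
$$
This is the classical coefficient $a(m)$ times a value of the Whittaker function at a point that stays in a compact set. Implied constants may depend on $F,n,\psi,S,\Omega,\varphi$, on fixed test functions and on $\eps,\theta,\eta$. They never depend on $m$, $y$ or the auxiliary ideals.

Here is the bound valid for all indices.

\begin{Th}
\label{Th1}
Let $\varphi$ be admissible and $0<\theta<\frac1{16}\log2$. Then
$$
a(m,y)\ll|m|^{1/4}\exp\Bigl(-\theta\,\frac{\log|m|}{\log\log|m|}\Bigr).
$$
\end{Th}

\noindent
3.3 For $v\notin S$ define the Hecke operator
$$
(T_v\varphi)(g)=q_v^{-n}\sum_{\gamma\in K_vh(\varpi_v^n)K_v/K_v}\varphi(g\gamma).
$$
Call $\varphi$ a {\it Hecke eigenform} if it is an eigenfunction of every $T_v$, $v\notin S$.

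\begin{Th}
\label{Th2}
Let $\varphi$ be admissible, and let $\gd$ be a squarefree ideal dividing $m$. The bound
$$
|a(m,y)|^2\ll|m|^{\eps}\Bigl(\frac{\N\gd}{L}+L^{2n}\Bigl(\frac{|m|}{\N\gd}\Bigr)^{1/2}\Bigr)
$$
holds for $L=1$. If $\varphi$ is a Hecke eigenform, it holds uniformly for $1\le L\le|m|$.
\end{Th}

\begin{Cor}
\label{Cor1}
Let $\varphi$ be admissible, $m$ squarefree and $0<\eta\le\frac13$.

\smallskip\noindent
1) If $\varphi$ is a Hecke eigenform and all prime factors of $m$ have norm at most $|m|^{1-\eta}$, then
$$
a(m,y)\ll|m|^{\frac14-\frac{\eta}{8n+4}+\eps}.
$$
2) If all prime factors of $m$ have norm at most $|m|^{\eta}$, then $a(m,y)\ll|m|^{\frac16+\frac{\eta}6+\eps}$.
\end{Cor}

\noindent
3.4 For $0\ne c\in\cO_S$ consider the Gauss sum of order $n$
$$
g(m,c)=\prod_{v\notin S,\ v(c)>0}\ \sum_{\delta\in(\cO_v/c)^*}(c,\delta)_v\,\psi_v(-m\delta/c).
$$
Fix a smooth function $V$ of compact support on $F_S^*$.

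\begin{Cor}
\label{Cor2}
Theorem~\ref{Th1}, and Theorem~\ref{Th2} with $L=1$, remain true with $a(m,y)$ replaced by
$$
|m|^{-1/2}\sum_{0\ne c\in\cO_S}g(m,c)V(cy).
$$
\end{Cor}

This sum has about $|m|^{1/2}$ terms, typically of size $|m|^{1/4}$. So, we get cancellation among Gauss sums at the length $|m|^{1/2}$, where the functional equation of Kubota's series gives none.

\Sec{4. Local calculations}

\noindent
4.1 In this section $v\notin S$, and we drop $v$ from $\cO_v,\gp_v,\varpi_v,q_v,\psi_v$. The formula $\chi(\delta)=(\varpi,\delta)_v$ defines a character of $(\cO/\gp)^*$ of exact order $n$. One has $(c,\delta)_v=\chi(\delta)^{v(c)}$ for $\delta\in\cO^*$. For $j=v(c)\ge1$ set
$$
\Kl_v(c)=\sum_{\delta\in(\cO/\gp^j)^*}\chi(\delta)^j\,\psi\bigl(-m(\delta+\delta^{-1})/c\bigr).
$$
Set $\Kl_v(c)=1$ for $v(c)=0$.

\begin{Lm}
\label{Lm_Kl}
Let $j=v(c)\ge1$ and $l=v(m)$.

\smallskip\noindent
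1) If $j\le l$ then $|\Kl_v(c)|\le q^j$, and $\Kl_v(c)=0$ unless $n$ divides $j$.

\noindent
2) If $j>l$ then $|\Kl_v(c)|\le2q^{(j+l)/2}$.

\noindent
3) If $j=2$ and $l=0$ then $\Kl_v(c)=q\bigl(\psi(2m/c)+\psi(-2m/c)\bigr)$.
\end{Lm}

\begin{proof}
1) The additive character is trivial, and we are summing $\chi^j$.

\smallskip\noindent
2) Set $i=j-l$ and $x=-m/c$, so $v(x)=-i$. Then
$$
\Kl_v(c)=q^l\sum_{\delta\in(\cO/\gp^i)^*}\chi(\delta)^j\psi(x(\delta+\delta^{-1})).
$$
For $i=1$ the last sum is a twisted Kloosterman sum over a finite field, of absolute value at most $2q^{1/2}$ by \cite{W}.

Let $i\ge2$ and $r=\lfloor i/2\rfloor$. Replacing $\delta$ by $\delta(1+t)$ with $t\in\gp^{i-r}$ multiplies the summand by $\psi(x(\delta-\delta^{-1})t)$. Since $q$ is odd, averaging over $t$ leaves only the terms $\delta=\pm(1+z)$ with $z\in\gp^r/\gp^i$. For them $\delta+\delta^{-1}\equiv\pm(2+z^2)$ modulo $\gp^i$, because $3r\ge i$. The sum of $\psi(\pm xz^2)$ equals $q^r$ for $i$ even, and $q^r$ times a quadratic Gauss sum for $i$ odd. In both cases its absolute value is $q^{i/2}$.

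\smallskip\noindent
3) Take $i=2$ in this calculation and note that $\chi(\pm1)^2=1$.
\end{proof}

\noindent
4.2 {\scshape Projection on a square class\ } Assume $v(m)=0$. Let $f$ be a continuous genuine function of compact support on $G(F)\backslash\tG_{\A}$, right invariant under $K_v$. For $\xi\in\cO/\gp$ set
$$
f_{\xi}(g)=q^{-1}\sum_{x\in\gp^{-1}/\cO}\psi(-\xi x)f(gu(x)),
$$
where $u(x)\in\tG_v$. Let $\Pi_vf$ be the sum of $f_{\xi}$ over the $(q-1)/2$ classes $\xi$ such that $\xi/m$ is a nonzero square modulo $\gp$.

\begin{Pp}
\label{Pp_proj}
1) $\Pi_vf$ is right invariant under $K_v(2)$.

\noindent
2) $W_m(\Pi_vf,g)=W_m(f,g)$ for $g\in\tG_S$.

\noindent
3) $\|\Pi_vf\|^2=\frac{q-1}{2q}\|f\|^2$.
\end{Pp}

\begin{proof}
1) Invariance under $u(\cO)$ is clear. For $t\in\cO^*$ right translation by $h(t)$ sends $f_{\xi}$ to $f_{\xi t^{-2}}$, so it preserves $\Pi_vf$. Let $x\in\gp^{-1}$ and $c\in\gp^2$. The element $u(-x)\bar u(c)u(x)$ lies over the integral matrix
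$$
\begin{pmatrix}1-cx&-cx^2\\c&1+cx\end{pmatrix}.
$$
For fixed $x$ we get a homomorphism $\gp^2\to K_v\times\mu_n$. Its second component is trivial, because $\gp^2$ is $n$-divisible. Hence $f(g\bar u(c)u(x))=f(gu(x))$, and each $f_{\xi}$ is invariant under $\bar u(\gp^2)$.

\smallskip\noindent
2) Since $g$ commutes with $\tG_v$, we have $W_m(f,gu(x))=\psi(mx)W_m(f,g)$. So, only $\xi\equiv m$ contributes, and it contributes $W_m(f,g)$.

\smallskip\noindent
3) The matrix coefficient $\beta(g)=\langle f(\cdot\,g),f\rangle$ on $\tG_v$ is genuine and $K_v$-biinvariant. For $t\in\cO^*$ we have $h(\varpi)h(t)=\chi(t)^2h(t)h(\varpi)$ by (\ref{steinberg}). As $n\ge3$, the character $\chi^2$ is nontrivial, so $\beta(h(\varpi))=0$. If $v(x)=-1$ then $u(x)\in\mu_nK_vh(\varpi)K_v$, so $\beta(u(x))=0$.

Thus the $q$ translates of $f$ by $u(x)$, $x\in\gp^{-1}/\cO$, are pairwise orthogonal. It follows that the $f_{\xi}$ are pairwise orthogonal and $\|f_{\xi}\|^2=q^{-1}\|f\|^2$.
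\end{proof}

\noindent
4.3 {\scshape A Hecke relation\ } For an admissible $\varphi$ set
$$
b_{v,j}=|m|^{1/2}q^j\,W_m(\varphi,h(y)h(\varpi^j)),
$$
where $h(\varpi^j)\in\tG_v$. So, $b_{v,0}=a(m,y)$.

\begin{Lm}
\label{Lm_Hecke}
If $T_v\varphi=\lambda\varphi$ and $v(m)=0$ then $|a(m,y)|\le(2n+2)\max_{1\le j\le2n}|b_{v,j}|$.
\end{Lm}

\begin{proof}
Conjugation by $h(\varpi^n)$ sends the generators of $K_v(2n)$ into $K_v$, because $\varpi^n$ is an $n$-th power. So, $K_vh(\varpi^n)K_v$ maps bijectively onto the corresponding double coset in $G(F_v)$.

Its right cosets have representatives $\zeta u(x)h(\varpi^i)$ with $\zeta\in\mu_n$, $|i|\le n$ and $x\in\gp^{i-n}/\gp^{2i}$. There are at most $q^{n+i}$ of them for each $i$, and exactly one for $i=-n$. Therefore
$$
\lambda b_{v,j}=\sum_{i=-n}^nc_{j,i}\,b_{v,j+i},\qquad|c_{j,i}|\le1,\quad|c_{j,-n}|=1 .
$$
Right invariance under $u(\cO)$ gives $b_{v,j}=0$ for $j<0$. Let $M$ be the maximum in the statement. The cases $j=0$ and $j=n$ give
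$$
|\lambda b_{v,0}|\le|b_{v,0}|+nM,\qquad|b_{v,0}|\le(|\lambda|+2n)M .
$$
Use the first inequality if $|\lambda|\ge2$ and the second otherwise.
\end{proof}

\noindent
4.4 {\scshape Orbital integrals\ } Call a continuous genuine function $\Phi$ {\it equivariant} if $\Phi(u(x)g)=\psi(mx)\Phi(g)$. For two such functions on $\tG_v$, compactly supported modulo $U$, set
\begin{align*}
\langle\Phi,\Phi'\rangle&=\int_{U(F_v)\backslash G(F_v)}\Phi\ov{\Phi'},\\
I(c;\Phi,\Phi')&=\int_{U(F_v)\backslash G(F_v)}\int_{F_v}\Phi(\sigma(c)u(x)g)\,\ov{\Phi'(g)}\,\psi(-mx)\,dx\,dg .
\end{align*}
The first pairing also makes sense when only $\Phi'$ has such support. We use the same terms and notation over $F_S$ and $\A$.

For $e,j\ge0$ define equivariant functions $\Phi_v^e$ and $\Psi_v^j$ as follows.
\begin{itemize}
\item $\Phi_v^e$ is supported on $\mu_nU(F_v)K_v(e)$ and equals $\iota_v(e)=[K_v:K_v(e)]$ on $K_v(e)$.
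\item $\Psi_v^j$ is supported on $\mu_nU(F_v)h(\varpi^j)K_v$ and equals $q^{-j}$ on $h(\varpi^j)K_v$.
\end{itemize}
Note that $\Phi_v^0=\Psi_v^0$. The supports have volumes $\iota_v(e)^{-1}$ and $q^{2j}$ in $U(F_v)\backslash G(F_v)$. So, $\|\Phi_v^e\|^2=\iota_v(e)$ and $\|\Psi_v^j\|=1$. If $W$ is equivariant and right invariant under $K_v(e)$, resp. $K_v$, then
\begin{equation}
\label{evaluate}
\langle W,\Phi_v^e\rangle=W(1),\qquad\mbox{resp.}\qquad\langle W,\Psi_v^j\rangle=q^jW(h(\varpi^j)).
\end{equation}

\begin{Lm}
\label{Lm_orb}
1) $I(c;\Phi_v^e,\Phi_v^e)$ equals $\iota_v(e)\Kl_v(c)$ if $v(c)\ge e$, and vanishes otherwise.

\noindent
2) $|I(c;\Psi_v^i,\Psi_v^j)|\le q^{v(c)}$, and this integral vanishes unless $v(c)\ge-i-j$.
\end{Lm}

\begin{proof}
1) By (\ref{evaluate}), the integral equals $\int\Phi_v^e(\sigma(c)u(x))\psi(-mx)dx$. The bottom row of $\sigma(c)u(x)$ is $(c,cx)$. On the support this row is primitive and $c\in\gp^e$.

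If $v(c)=e=0$ then $x\in\cO$ and $\sigma(c)u(x)\in K_v$, so we get $1$. If $v(c)\ge\max(e,1)$ then $x=\delta/c$ with $\delta\in\cO^*$. From (\ref{steinberg}) and $(\delta,-\delta)_v=1$ we get $\sigma(c)=(c,\delta)_v\,h(\delta^{-1})w(-\delta/c)$. Hence
\begin{equation}
\label{bruhat}
\sigma(c)u(\delta/c)=(c,\delta)_v\;u(-1/(c\delta))\;h(\delta^{-1})\bar u(c/\delta).
\end{equation}
The last two factors lie in $K_v(e)$, and the formula follows.

\smallskip\noindent
2) The integral equals $q^j\int\Psi_v^i(\sigma(c)u(x)h(\varpi^j))\psi(-mx)dx$. On the support the bottom row $(c\varpi^j,cx\varpi^{-j})$ has norm $q^i$. So, $v(c)\ge-i-j$, and $x$ lies in a set of measure at most $q^{i-j+v(c)}$. It remains to use $|\Psi_v^i|\le q^{-i}$.
\end{proof}

\Sec{5. Poincar\'e series}

\noindent
5.1 Fix $\alpha$ as in Sect.~3.2. Define an equivariant function on $\tG_S$ by
$$
\Phi_S(g)=|m|^{1/2}\int_{F_S}\alpha(h(y)^{-1}u(x)g)\psi(-mx)\,dx .
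$$
For every equivariant $W$ on $\tG_S$ we then have
\begin{equation}
\label{evaluateS}
\langle W,\Phi_S\rangle=|m|^{1/2}\int_{G(F_S)}W(h(y)g)\ov{\alpha(g)}\,dg .
\end{equation}
At the places of $S$ trivial estimates will be enough.

\begin{Lm}
\label{Lm_S}
We have $\|\Phi_S\|\ll1$ and $I(c;\Phi_S,\Phi_S)\ll|c|^{-1}$ for $c\in F^*$. There is a constant $C$ such that the last integral vanishes unless $c$ lies in
$$
\cB=\{c\in F^*\mid\ |c/m|_v\le C\ \mbox{for all}\ v\in S\}.
$$
\end{Lm}

\begin{proof}
Write $r_1(g),r_2(g)$ for the rows of $g$. The map $r_2$ identifies $U(F_S)\backslash G(F_S)$ with $\prod_{v\in S}(F_v^2-\{0\})$, and the invariant measure with an additive Haar measure. Substitute $y^2x$ for $x$ in the definition of $\Phi_S$. As $|y|^2\asymp|m|^{-1}$, we get $\Phi_S\ll|m|^{-1/2}$.

Besides, $\Phi_S(g)=0$ unless $y\,r_2(g)\in\cC$, where $\cC$ is the image of the support of $\alpha$ under $r_2$. This is a fixed compact subset of $\prod_{v\in S}(F_v^2-\{0\})$. So, the support of $\Phi_S$ has measure $O(|m|)$, and $\|\Phi_S\|\ll1$.

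The integrand of $I(c;\Phi_S,\Phi_S)$ vanishes unless both $y\,r_2(g)$ and $yc\,(r_1(g)+x\,r_2(g))$ lie in $\cC$. The determinant of these two vectors is $\pm cy^2$. It is therefore bounded, and $my^2\in\Omega$ gives $c\in\cB$. For each $v\in S$ the $v$-component of $y\,r_2(g)$ is bounded away from zero. So, for fixed $g$ the element $cx$ lies in a set of bounded measure. The integral is thus $\ll|m|^{-1}\cdot|m|\cdot|c|^{-1}$.
\end{proof}

\noindent
5.2 Call a product $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi_v$ {\it standard} if each $\Phi_v$ is some $\Phi_v^{e_v}$ or $\Psi_v^{j_v}$, and almost all of them are $\Phi_v^0$. Put $j_v=0$ in the first case and $e_v=0$ in the second. Set $Q(\Phi)=\prod_vq_v^{j_v}$.

For a finite linear combination $\Phi$ of standard products set
$$
P_{\Phi}(g)=\sum_{\gamma\in U(F)\backslash G(F)}\Phi(\gamma g).
$$
Since $\Phi$ has compact support modulo $U(F)$, this is a continuous genuine function of compact support on $G(F)\backslash\tG_{\A}$. Unfolding gives $\langle f,P_{\Phi}\rangle=\langle W_m(f,\cdot),\Phi\rangle$ for every continuous genuine $f$ on this quotient.

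Suppose that $\Phi$ is standard and $f$ is right invariant under all $K_v(e_v)$, $v\notin S$. Then (\ref{evaluate}) and (\ref{evaluateS}) give
\begin{equation}
\label{unfold}
\langle f,P_{\Phi}\rangle=|m|^{1/2}\,Q(\Phi)\;W_m\Bigl(f*\alpha,\ h(y)\prod_{v\notin S}h(\varpi_v^{j_v})\Bigr).
\end{equation}

\begin{Pp}
\label{Pp_Poincare}
Let $\Phi$ be a finite linear combination of standard products $\Phi'$, each with $Q(\Phi')\le Q$.

\smallskip\noindent
1) We have $\|P_{\Phi}\|^2\le2\|\Phi\|^2+\sum_{c\in F^*}|I(c;\Phi,\Phi)|$.

\smallskip\noindent
2) For fixed $f\in\cT$ we have $\langle f,P_{\Phi}\rangle\ll(\log(Q|m|))^{O(1)}\|P_{\Phi}\|$.
\end{Pp}

\begin{proof}
1) The set $U(F)\backslash G(F)$ is represented by the elements $h(t)$ and $\sigma(c)u(\xi)$, with $t,c\in F^*$ and $\xi\in F$. The term $h(t)$ contributes to $W_m$ only if $t^2=1$. So,
$$
W_m(P_{\Phi},g)=\sum_{t=\pm1}\Phi(h(t)g)+\sum_{c\in F^*}\int_{\A}\Phi(\sigma(c)u(x)g)\psi(-mx)\,dx .
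$$
Pair this with $\Phi$, and apply the Cauchy--Schwarz inequality to the first two terms.

\smallskip\noindent
2) Let $\Phi(g)\ne0$ and $r_0=(0,1)$. The description of the supports gives $1\ll\|r_0g\|\ll Q|m|^{1/2}$. Let $0\ne r\in F^2$. If $r$ is proportional to $r_0$ then $\|rg\|=\|r_0g\|$. Otherwise the product formula for $\det(rg,r_0g)\in F^*$ gives $\|rg\|\,\|r_0g\|\gg1$.

Thus $\hgt\ll Q|m|^{1/2}$ on the support of $P_{\Phi}$. Apply the Cauchy--Schwarz inequality on this support.
\end{proof}

For two standard products the adelic integral $I$ is the product of the local ones. So, it is controlled by Lemmas~\ref{Lm_orb} and \ref{Lm_S}.

\Sec{6. Levels prime to the index}

\noindent
6.1 Let $\gr$ be a product of $s\ge0$ distinct primes not dividing $m$, with $R=\N\gr\le|m|$. Write $P(\gr)$ for the Poincar\'e series of the standard product with factors $\Phi_v^2$ for $v\mid\gr$ and $\Phi_v^0$ at the other places outside $S$. Write $P$ for the series with all factors $\Phi_v^0$. In this section $X\lesssim Y$ means $X\ll(\log|m|)^{O(1)}Y$. Set
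$$
\iota=\prod_{v\mid\gr}\iota_v(2)=\prod_{v\mid\gr}(q_v^2+q_v),
$$
so $\iota\lesssim R^2$ by Mertens' estimate.

\begin{Lm}
\label{Lm_descent}
We have $\|P\|^2\le2^{-s}\|P(\gr)\|^2$.
\end{Lm}

\begin{proof}
Apply the operators $\Pi_v$, $v\mid\gr$, to $P$ one after another, and call the result $P^{\flat}$. Each of them preserves invariance at the other places, so Proposition~\ref{Pp_proj} applies at every step. By its parts 1), 2) and by (\ref{unfold}), we have $\langle P,P\rangle=\langle P^{\flat},P(\gr)\rangle$. By part 3), $\|P^{\flat}\|\le2^{-s/2}\|P\|$. Hence $\|P\|^2\le2^{-s/2}\|P\|\,\|P(\gr)\|$.
\end{proof}

\begin{Pp}
\label{Pp_level}
We have $\|P(\gr)\|^2\lesssim2^{s/2}\bigl(|m|^{\eps}R^2+|m|^{1/2}\bigr)$.
\end{Pp}

\begin{proof}
\Step1 Set $\kappa_v(c)=q_v^{-v(c)/2}|\Kl_v(c)|$. Proposition~\ref{Pp_Poincare} together with Lemmas~\ref{Lm_orb} and \ref{Lm_S} gives
\begin{equation}
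\label{Sigma}
\|P(\gr)\|^2\ll\iota\,(1+\Sigma),\qquad\Sigma=\sum_{c\in\cB\cap\gr^2}|c|^{-1/2}\prod_{v\notin S}\kappa_v(c).
\end{equation}
Let $\gb(c)$ be the product of $\gp_v^{v(c)}$ over the places $v\notin S$ with $1\le v(c)\le v(m)$. This ideal divides $m$, so it is prime to $\gr$. By Lemma~\ref{Lm_Kl}, 1), the term of $c$ vanishes unless $\gb(c)$ is an $n$-th power.

Let $\Sigma_{\gb}$ be the part of $\Sigma$ with $\gb(c)=\gb$. By the Cauchy--Schwarz inequality, $\Sigma_{\gb}^2\le\Sigma'\Sigma''$, where
$$
\Sigma'=\sum_{c\in\cB\cap\gb\gr^2}\ \prod_{v\mid\gr}\kappa_v(c)^2,\qquad
\Sigma''=\sum_{\substack{c\in\cB\cap\gr^2\\ \gb(c)=\gb}}|c|^{-1}\prod_{v\notin S,\ v\nmid\gr}\kappa_v(c)^2 .
$$

\Step2 Let $v\mid\gr$. Define a function $\nu_v$ on $\gp_v^2/\gp_v^4$ by
$$
\nu_v(c)=\begin{cases}2+\psi_v(4m/c)+\psi_v(-4m/c),&v(c)=2,\\ 4,&v(c)\ge3.\end{cases}
$$
By Lemma~\ref{Lm_Kl}, 2) and 3), we have $\kappa_v^2\le\nu_v$. As $c$ runs through the classes of valuation $2$, the element $4m/c$ runs once through the classes of valuation $-2$ in $F_v/\cO_v$. The sum of $\psi_v$ over the latter classes is zero. So, the sum of all values of $\nu_v$ is
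$$
2(q_v^2-q_v)+4q_v=2\iota_v(2).
$$
Split $\Sigma'$ into classes modulo $\gb\gr^4$. The Chinese remainder theorem and Lemma~\ref{Lm_count}, 1) give
$$
\Sigma'\ll2^s\iota\,\Bigl(1+\frac{|m|}{R^4\N\gb}\Bigr).
$$

\Step3 By Lemma~\ref{Lm_count}, 2), an integral ideal has $\lesssim1$ generators in $\cB$, and none unless its norm is $O(|m|)$. Bound $\kappa_v$ by Lemma~\ref{Lm_Kl}, and majorize the resulting sum over ideals by an Euler product over the places with $q_v\ll|m|$. Its factors are as follows.
\begin{itemize}
\item For $v\mid\gr$ the factor is $\sum_{j\ge2}q_v^{-j}=q_v^{-2}(1-q_v^{-1})^{-1}$.
\item For $v\mid\gb$ the valuation $j$ of $c$ is prescribed, and $q_v^{-j}\kappa_v^2\le1$.
\item For the other $v$ we have $j=0$ or $j>l=v(m)$. The factor is at most $1+\sum_{j>l}4q_v^{l-j}=1+4/(q_v-1)$.
\end{itemize}
Mertens' estimate gives $\Sigma''\lesssim R^{-2}$.

\Step4 We have shown that
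$$
\Sigma_{\gb}\lesssim2^{s/2}\bigl(1+|m|^{1/2}R^{-2}\N\gb^{-1/2}\bigr).
$$
There are $O(|m|^{\eps})$ divisors $\gb$ of $m$. The sum of $\N\gb^{-1/2}$ over all $n$-th powers converges, because $n\ge3$. Sum over $\gb$ and substitute in (\ref{Sigma}).
\end{proof}

\noindent
6.2 {\it Proof of Theorem~\ref{Th1}.}\ We may assume $\varphi=f*\alpha$ with $f\in\cT$. By (\ref{unfold}), $a(m,y)=\langle f,P\rangle$. Proposition~\ref{Pp_Poincare}, 2), Lemma~\ref{Lm_descent} and Proposition~\ref{Pp_level} give
\begin{equation}
\label{final}
|a(m,y)|^2\lesssim2^{-s/2}\bigl(|m|^{\eps}R^2+|m|^{1/2}\bigr).
\end{equation}
Taking $s=0$ disposes of bounded $|m|$, so let $|m|$ be large.

Set $X=\log|m|/\log\log|m|$. Choose $\tau<\frac14$ with $\frac{\tau}4\log2>\theta$, and set $s=\lfloor\tau X\rfloor$. By the prime ideal theorem, there are $(3+o(1))X$ primes of norm at most $3\log|m|$, while $m$ has at most $(1+o(1))X$ distinct prime factors. So, we can form $\gr$ from $s$ of these primes. Then
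$$
R\le(3\log|m|)^s=|m|^{\tau+o(1)}.
$$
For small $\eps$ the second term of (\ref{final}) dominates, and we get $a(m,y)\lesssim2^{-s/4}|m|^{1/4}$. The strict inequality $\frac{\tau}4\log2>\theta$ absorbs the powers of $\log|m|$. \qed

\Sec{7. Levels dividing the index}

\noindent
7.1 Let $\gd$ be a squarefree ideal dividing $m$. Consider the standard product with factors $\Phi_v^1$ for $v\mid\gd$ and $\Phi_v^0$ at the other places outside $S$. Say that a standard product is {\it of level $\gd$} if it is obtained from this one by replacing at most one factor $\Phi_v^0$, with $v(m)=0$, by some $\Psi_v^j$.

\begin{Pp}
\label{Pp_divisor}
Let $\Phi,\Phi'$ be of level $\gd$ and $0<\eps\le\frac12$. Then $\|\Phi\|^2\ll|m|^{\eps}\N\gd$ and
$$
\sum_{c\in F^*}|I(c;\Phi,\Phi')|\ll\bigl(Q(\Phi)Q(\Phi')\bigr)^{1/2+\eps}\,|m|^{1/2+2\eps}\,\N\gd^{-1/2}.
$$
\end{Pp}

\begin{proof}
We have $\|\Phi\|^2=\|\Phi_S\|^2\prod_{v\mid\gd}(q_v+1)$, which gives the first assertion.

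By Lemma~\ref{Lm_count}, 2), a fractional ideal $\gc$ has $O((|m|/\N\gc)^{1/2+\eps})$ generators in $\cB$. Combining this with Lemma~\ref{Lm_S}, we get
$$
\sum_c|I(c;\Phi,\Phi')|\ll|m|^{1/2+\eps}\prod_{v\notin S}Z_v,\qquad
Z_v=\sum_{j\in{\mathbb Z}}q_v^{-j(3/2+\eps)}\sup_{v(c)=j}|I(c;\Phi_v,\Phi'_v)| .
$$
We estimate $Z_v$ by Lemmas~\ref{Lm_Kl} and \ref{Lm_orb}.

Suppose first that $l=v(m)\ge1$. Since $n\ge3$,
$$
\sum_{j\ge1}q_v^{-3j/2}\sup_{v(c)=j}|\Kl_v(c)|\le\sum_{i\ge1}q_v^{-ni/2}+2q_v^{l/2}\sum_{j>l}q_v^{-j}\ll q_v^{-3/2}.
$$
If $v\nmid\gd$, this gives $Z_v=1+O(q_v^{-3/2})$. If $v\mid\gd$, the term $j=0$ is absent and the others are multiplied by $q_v+1$, so $Z_v\ll q_v^{-1/2}$.

Now let $v(m)=0$. If both factors are $\Phi_v^0$ then $Z_v=1+O(q_v^{-1-\eps})$. There are at most two other places. If the factors at such a place are $\Psi_v^i,\Psi_v^{i'}$ then
$$
Z_v\le\sum_{j\ge-i-i'}q_v^{-j(1/2+\eps)}\ll q_v^{(i+i')(1/2+\eps)}.
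$$
Multiply these bounds. The product of the implied constants over $v\mid\gd$ is $O(|m|^{\eps})$.
\end{proof}

\noindent
7.2 {\it Proof of Theorem~\ref{Th2}.}\ Write $\varphi=\sum_if_i*\alpha_i$ with $f_i\in\cT$.

\Step1 Take $\Phi$ of level $\gd$ with $Q(\Phi)=1$, and let $P_i$ be its Poincar\'e series formed with $\alpha=\alpha_i$. By (\ref{unfold}), $a(m,y)=\sum_i\langle f_i,P_i\rangle$. Propositions~\ref{Pp_Poincare} and \ref{Pp_divisor} give the case $L=1$. As $\eps$ is arbitrary, we may now assume that $|m|$ is large and $|m|^{\eps}\le L\le|m|$.

\Step2 Let $\cL$ be the set of places $v\notin S$ with $v(m)=0$ and $L<q_v\le2L$. By the prime ideal theorem, $\#\cL\gg L/\log L$. For $v\in\cL$ Lemma~\ref{Lm_Hecke} provides $1\le j_v\le2n$ and a complex number $z_v$ with $|z_v|=1$ such that
$$
\bar z_v\,b_{v,j_v}\ge|a(m,y)|/(2n+2).
$$
Let $\Phi^{(v)}$ be the standard product of level $\gd$ with the factor $\Psi_v^{j_v}$ at $v$, so $Q(\Phi^{(v)})\le(2L)^{2n}$. Set $\Phi=\sum_{v\in\cL}z_v\Phi^{(v)}$, and now let $P_i$ be the Poincar\'e series of this $\Phi$ formed with $\alpha_i$. By (\ref{unfold}),
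$$
\#\cL\,|a(m,y)|\le(2n+2)\sum_i|\langle f_i,P_i\rangle| .
$$
The functions $\Phi^{(v)}$ have disjoint supports. So, Propositions~\ref{Pp_Poincare}, 1) and \ref{Pp_divisor} give
$$
\|P_i\|^2\ll|m|^{O(\eps)}\Bigl(\#\cL\,\N\gd+(\#\cL)^2L^{2n}(|m|/\N\gd)^{1/2}\Bigr).
$$
Apply Proposition~\ref{Pp_Poincare}, 2) and divide by $(\#\cL)^2$. \qed

\medskip\noindent
7.3 {\it Proof of Corollary~\ref{Cor1}.}\ 1) There is a divisor $\gd$ of $m$ with $|m|^{\eta}\le\N\gd\le|m|^{1-\eta}$. Indeed, if some prime factor has norm at least $|m|^{\eta}$, take it. Otherwise multiply prime factors until the norm reaches $|m|^{\eta}$; it is then less than $|m|^{2\eta}\le|m|^{1-\eta}$.

Passing to the complementary divisor if necessary, we get $|m|^{\eta}\le\N\gd\le|m|^{1/2}$. For $L=|m|^{\eta/(4n+2)}$ both terms in the parentheses in Theorem~\ref{Th2} are at most $|m|^{1/2}/L$.

\smallskip\noindent
2) Multiplying prime factors in the same way, we find $\gd$ with $|m|^{(1-2\eta)/3}\le\N\gd\le|m|^{(1+\eta)/3}$. Apply Theorem~\ref{Th2} with $L=1$. \qed

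\Sec{8. Sums of Gauss sums}

\noindent
{\it Proof of Corollary~\ref{Cor2}.}\ The $n$-th powers have finite index in $F_S^*$. Replacing $V$ and $\Omega$ by finitely many multiplicative translates, we may assume that $y$ is an $n$-th power. Then $\sigma(c)h(y)=\sigma(cy)$ in $\tG_S$ by (\ref{steinberg}).

Choose a smooth function $\omega$ of compact support on $F_S$ such that $\hat\omega(\xi)=\int\omega(x)\psi(-\xi x)dx$ has no zeros on $\Omega$. Any nonzero $\omega\ge0$ supported close enough to $0$ will do. Define a smooth function $\Theta_S$ on $\tG_S$, vanishing outside the big Bruhat cell, by
$$
\Theta_S(\zeta u(x')\sigma(t)u(x))=\zeta\,V(t)\,\omega(x).
$$
For $v\notin S$ let $\Theta_v$ be the genuine function supported on $\mu_nU(F_v)K_v$ and equal to $1$ on $U(F_v)K_v$. Let $\Theta$ be the product of these functions, and set
$$
\varphi(g)=\sum_{\gamma\in U(F)\backslash G(F)}\Theta(\gamma g).
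$$
This function is smooth, of compact support modulo $G(F)$, and independent of $m$ and $y$. In particular, it is admissible.

Calculate $W_m(\varphi,h(y))$ as in Proposition~\ref{Pp_Poincare}. The terms $h(t)$ give zero, because $m\ne0$. Consider the term of $c\in F^*$. By (\ref{bruhat}), the product of the integrals over $v\notin S$ is $g(m,c)$ for $c\in\cO_S$, and it is zero otherwise. The integral over $F_S$ is $V(cy)\,|y|^2\,\hat\omega(my^2)$. Hence
$$
a(m,y)=|my^2|\;\hat\omega(my^2)\;|m|^{-1/2}\sum_{0\ne c\in\cO_S}g(m,c)V(cy).
$$
The first two factors are bounded away from zero, so Theorems~\ref{Th1} and \ref{Th2} give the result. \qed

\Sec{Appendix A. Counting moduli}

\noindent
We record two standard facts about the set $\cB$ of Lemma~\ref{Lm_S}.

\begin{Lm}
\label{Lm_count}
1) For a nonzero ideal $\gq$, each class in $\cO_S/\gq$ contains $O(1+|m|/\N\gq)$ elements of $\cB$.

\smallskip\noindent
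2) A fractional ideal $\gc$ has no generator in $\cB$ unless $\N\gc\ll|m|$. The number of its generators in $\cB$ is $O\bigl(\log(2+|m|/\N\gc)^{\#S-1}\bigr)$.
\end{Lm}

\begin{proof}
1) For an idele $z$, the number of $\xi\in F$ with $|\xi|_v\le|z|_v$ for all $v$ is $O(1+\prod_v|z|_v)$ (\cite{La}, Ch.~V, Sect.~1). The differences of the elements to be counted satisfy such conditions with $\prod_v|z|_v\ll|m|/\N\gq$.

\smallskip\noindent
2) For a generator $c\in\cB$, the numbers $|c/m|_v$, $v\in S$, are at most $C$, and their product is $\N\gc/|m|$. This gives the first assertion. It also shows that each $\log|c/m|_v$ is $O(\log(2+|m|/\N\gc))$. Two generators differ by an $S$-unit, so the bound follows from Dirichlet's unit theorem.
\end{proof}

\end{document}
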